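\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}

\def\AA{\mathbb{A}}\def\CC{\mathbb{C}}\def\ZZ{\mathbb{Z}}
\def\bP{\mathbf{P}}\def\bI{\mathbf{I}}\def\VV{\mathbb{V}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cM{\mathcal{M}}\def\cO{\mathcal{O}}
\def\fa{\mathfrak{a}}\def\fb{\mathfrak{b}}\def\fc{\mathfrak{c}}\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}\def\fk{\mathfrak{k}}\def\fm{\mathfrak{m}}\def\fn{\mathfrak{n}}
\def\fp{\mathfrak{p}}\def\ft{\mathfrak{t}}\def\fu{\mathfrak{u}}\def\fz{\mathfrak{z}}
\def\fsl{\mathfrak{sl}}
\def\al{\alpha}\def\ga{\gamma}\def\la{\lambda}\def\La{\Lambda}
\newcommand{\tl}[1]{[\![#1]\!]}
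\newcommand{\lr}[1]{(\!(#1)\!)}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\ad}{\operatorname{ad}}
\newcommand{\hgt}{\operatorname{ht}}\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\End}{\operatorname{End}}
\newcommand{\gr}{\operatorname{gr}}\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Bun}{\operatorname{Bun}}\newcommand{\KL}{\operatorname{KL}}

\title{Kostant slices for parahoric subalgebras and the Hitchin base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\bP$ be a parahoric subgroup of the loop group of a complex semisimple group. We prove that the $\bP$-invariant functions on the Lie algebra of its pro-unipotent radical form a polynomial ring, over which the ring of all functions is free, and we compute the degrees of the generators. For Richardson orbits, this parametrizes the closures of the Kazhdan--Lusztig strata by finite maps from affine spaces. We deduce that every parabolic Hitchin system in genus at least two is flat over an affine space, that Langlands dual systems have the same base, and that the Feigin--Frenkel theorem extends to all parabolic vacuum modules.
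\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $G$ be a connected semisimple group over $\CC$ with Lie algebra $\fg$, and let $\chi:\fg\to\fc=\fg/\!/G$ be the adjoint quotient. For a nilpotent orbit $\cO$, Yun \cite{Y} studies the image $(L^{\heartsuit}\fc)_{\overline\cO}$ under $\chi$ of the generically regular semisimple elements of $\overline\cO+t\fg\tl t$. By \cite[Theorem 6.1]{Y}, it is the closure of the stratum labelled by the Kazhdan--Lusztig class $\KL(\cO)$ of \cite{KL}, and its codimension is the dimension of the Springer fiber.

These sets govern the bases of Hitchin systems with nilpotent residues. Their equations are nonlinear in general, and they can be singular \cite{BK}. It is predicted in physics \cite{CDT} that a natural finite cover is nevertheless an affine space: the Coulomb branch of a theory of class $\mathcal S$ should be freely generated.

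We prove this for all Richardson orbits in all types. It is a special case of an analogue, for an arbitrary parahoric subalgebra, of the theorems of Chevalley and Kostant on $\CC[\fg]^G$.

\subsection{Parahoric subalgebras}
Fix a maximal torus $T$ and a Borel subgroup $B=TN$. Let $r$ be the rank, $W$ the Weyl group, $R\supset R^+$ the roots, and $\al_i$ the simple roots. Let $\fa\subset\ft$ be the real span of the coroots, with a $W$-invariant Euclidean norm. Write $\La\subset\fa$ for the coweight lattice, $\widetilde W=W\ltimes\La$, and $\rho$ for the half sum of the positive coroots. Put $F=\CC\lr t$ and $\cO_F=\CC\tl t$.

For $x\in\fa$, give $\fg_\al t^n$ the \emph{$x$-degree} $n-\al(x)$, and $\ft t^n$ the $x$-degree $n$. Let $\fg_{x,s}\subset\fg(F)$ be the closed span of the elements of $x$-degree $\ge s$. Then $\fp_x=\fg_{x,0}$ is the Lie algebra of a parahoric subgroup $\bP_x$, and every parahoric subgroup is conjugate to one of these. The pro-unipotent radical $\bP_x^+$ has Lie algebra $\fp_x^+=\bigcup_{s>0}\fg_{x,s}$. The Levi factor $G_x$ has root system $R_x=\{\al\mid\al(x)\in\ZZ\}$. Our object of study is
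\[
A_x=\CC[\fp_x^+]^{\bP_x},\qquad \fc_x=\Spec A_x .
\]
An invariant has \emph{bidegree} $(d,n)$ if it is homogeneous of degree $d$ and has weight $n$ under loop rotation.

Let $a_1,\dots,a_r$ be homogeneous generators of $\CC[\fc]$, of degrees $d_i$. The coefficient $a_{i,n}$ of $t^n$ in $a_i$ is an invariant of bidegree $(d_i,n)$. So we have a map
\[
\fc_x\longrightarrow L^{++}\fc:=\Spec\CC[a_{i,n}\mid n\ge1].
\]

\subsection{The degrees}\label{ss:deg}
Let $\fz\subset\ft$ be the common kernel of the roots in $R_x$, and let $M$ be its centralizer in $G$. Let $x_M$ and $\La_M$ be the orthogonal projections of $x$ and $\La$ to the span of the coroots of $M$. Choose a shortest element $\la_M\in x_M+\La_M$ on which no root of $M$ vanishes. Choose $z\in\fz\cap\fa$ small and generic, and let $\la$ be the dominant $W$-conjugate of $\la_M+z$. For $d,n\ge1$ put
\begin{equation}\label{k}
\begin{split}
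k_\la(d,n)={}&\#\{\al\in R^+\mid\hgt\al=d-1,\ \al(\la)<n\}\\
&-\#\{\al\in R^+\mid\hgt\al=d,\ \al(\la)\le n\},
\end{split}
\end{equation}
where the first term is to be read as $r$ when $d=1$.

\begin{theorem}\label{th:main}
Let $x\in\fa$ be arbitrary.
\begin{enumerate}
\item $A_x$ is a polynomial ring with $k_\la(d,n)$ generators of bidegree $(d,n)$.
\item The map $\fc_x\to L^{++}\fc$ is finite.
\item $\CC[\fp_x^+]$ is a free $A_x$-module.
\item There is an isomorphism $\fc_x\cong\fc_\la$ over $L^{++}\fc$, and an affine subspace $S_\la\subset\fp_\la^+$ that maps isomorphically onto $\fc_\la$.
\end{enumerate}
\end{theorem}

\subsection{The parabolic case}\label{ss:par}
Let $Q=MU$ be a parabolic subgroup of $G$ with $T\subset M$, and let $\bP_x$ be its preimage in $G(\cO_F)$. Then $\fp_x^+=\fu+t\fg\tl t$, and we write $A_Q$ and $\fc_Q$ for $A_x$ and $\fc_x$. Here one can take $\la_M=\rho_M$.

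For example, let $G=\mathrm{SO}_8$ and $M=\mathrm{GL}_3\times\mathrm{GL}_1$. The generators have degrees $2,3$ for $n=1$, degrees $2,4,4$ for $n=2$, and degrees $2,4,4,6$ for each $n\ge3$. The generator of degree $3$ does not come from $\CC[\fc]$.

\begin{theorem}\label{th:dual}
The scheme $\fc_Q$ over $L^{++}\fc$ depends only on the triple $(\ft,W,W_M)$. In particular, a $W$-equivariant identification $\ft\cong\ft^*$ induces an isomorphism $\fc_Q\cong\fc_{Q^\vee}$, where $Q^\vee$ is the corresponding parabolic subgroup of the Langlands dual group.
\end{theorem}

\begin{cor}\label{c:strata}
Let $\cO$ be the Richardson orbit of $Q$. Then $(L^{\heartsuit}\fc)_{\overline\cO}$ is the set of generically regular semisimple points in the image of the affine space $\fc_Q$ under the finite map $\fc_Q\to L^{++}\fc$.
\end{cor}

\subsection{The Hitchin base}\label{ss:Hit}
Let $G$ be simply connected, and let $C$ be a smooth projective curve of genus $g\ge2$ with canonical bundle $K$. Let $D\subset C$ be finite. For each $c\in D$ fix a formal coordinate $t$ and a point $x_c\in\fa$. Let $\Bun$ be the stack of $G$-bundles with parahoric structure $\bP_{x_c}$ at each $c$, and let $\cM=T^*\Bun$. Near $c$, a Higgs field has the form $\ga\,dt/t$ with $\ga\in\fp_{x_c}^+$. So the Hitchin map lifts to
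\[
h:\cM\longrightarrow\cA:=\cA_0\times_{\prod_cL^{++}\fc}\prod_c\fc_{x_c},
\qquad\cA_0=\bigoplus_iH^0\big(C,K^{d_i}((d_i-1)D)\big).
\]

\begin{theorem}\label{th:global}
\begin{enumerate}
\item $\cA$ is an affine space of dimension $\dim\Bun$, finite over $\cA_0$.
\item The map $h$ is flat and surjective.
\item If all the structures are parabolic, then $H^0(\cM,\cO_\cM)=\CC[\cA]$.
\end{enumerate}
\end{theorem}

By Theorem \ref{th:dual}, Langlands dual parabolic data have the same base $\cA$.

Finally, the invariants can be quantized. For a character $\nu$ of $\fm=\Lie M$, let $\VV_\nu$ be the module of critical level over the affine Lie algebra $\widehat\fg$ induced from the character $\nu$ of $\Lie Q+t\fg\tl t$.

\begin{theorem}\label{th:crit}
For every $Q$ and $\nu$, the algebra $\End_{\widehat\fg}(\VV_\nu)$ is commutative, and its associated graded algebra for the PBW filtration is $A_Q$. Hence it is a polynomial ring, and $\VV_\nu$ is free over it.
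\end{theorem}

\subsection{Earlier work}
For $\bP_x=G(\cO_F)$, Theorem \ref{th:main} is the theorem on jets of invariants of \cite{RT,BD,EF}. For $x=\rho/m$ the image of $\fp_x^+$ is a linear space; see \cite{Zhu}.

Baraglia and Kamgarpour \cite{BK} computed the image of the parabolic Hitchin map for classical groups and $G_2$. With Varma \cite{BKVa}, they proved that parahoric Hitchin systems are completely integrable over $\Spec H^0(\cM,\cO_\cM)$. For classical groups, the affine base and its behavior under duality have been obtained type by type from characteristic polynomials \cite{SWW,BDDHP,WWW1,WWW2}. We know of no earlier proof for general parabolic subgroups in types $F_4$, $E_6$, $E_7$, $E_8$, or for general parahoric subgroups.

Theorem \ref{th:dual} and Corollary \ref{c:strata} refine, for Richardson orbits, Chua's theorem \cite{Ch} that $\KL$ is compatible with Langlands duality. Theorem \ref{th:crit} is due to Feigin and Frenkel for $Q=G$ (see \cite{Fr}), and to Frenkel and Gaitsgory \cite{FG} for $Q=B$.

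\subsection{Remarks on the proofs}
We bound $A_x$ from both sides. When $\la$ is as short as possible, a slice $S_\la$ of Kostant type is finite over $L^{++}\fc$, and $A_\la$ embeds in $\CC[S_\la]$. For the lower bound we deform the residue to a semisimple element, which replaces $G$ by $M$. The two bounds agree for the point $\la$ of \S\ref{ss:deg}. This point usually does not define the given parahoric subgroup, so we also show that $A_x$ is unchanged when $x$ crosses a wall.

This reduces everything to the vertices of the alcove. For parabolic subgroups only the origin is needed, and the proof uses no classification. The other vertices are treated in \S\ref{s:vert}, by a convexity argument in the building and a short list of cases.

Two ideas are borrowed. The slices are local versions of the upward flows of Hausel and Hitchin \cite{HH}, and their finiteness is the analogue of very stability. The deformation of the residue is the mass deformation of \cite{GW}.

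\section{Kostant slices}\label{s:slice}

\subsection{Conventions}
Our affine spaces may have infinitely many coordinates. These have positive weights, with finitely many below any bound. A graded morphism between such spaces with invertible differential at the origin is an isomorphism. A property holds at a \emph{general} point if it holds outside the zero set of a nonzero polynomial.

On $T$-invariant functions the $x$-degree equals the loop weight. Thus each weight space $(A_x)_n$ is finite-dimensional. Conjugation gives bigraded isomorphisms $A_x\cong A_{wx}$ over $L^{++}\fc$ for $w\in\widetilde W$. The ring $A_x$ is normal, being a ring of invariants in a polynomial ring.

Fix a principal $\fsl_2$-triple $(e,2\rho,f)$, with $f$ a sum of negative simple root vectors. We use Kostant's isomorphisms \cite{Ko}
\begin{equation}\label{Kos}
N\times(f+\fg^e)\xrightarrow{\ \sim\ }f+\fb,\qquad \chi:f+\fg^e\xrightarrow{\ \sim\ }\fc .
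\end{equation}
They are graded if an element of height $j$ has degree $j$ in $\fn=\Lie N$ and degree $j+1$ in $\fb$.

\subsection{The slice}
Let $\la\in\fa$ be regular and dominant, so that $f\in\fp_\la^+$. Put
\[
\fb_\la=\fb(F)\cap\fp_\la^+,\qquad N_\la=N(F)\cap\bP_\la,\qquad\fn_\la=\Lie N_\la .
\]
Then $\fb_\la\subset t\fb\tl t$, and $N_\la$ acts on $f+\fb_\la$. Give $\fg_\al t^n\subset\fb_\la$ the bidegree $(\hgt\al+1,n)$, and $\ft t^n$ the bidegree $(1,n)$. Choose a bigraded complement $V$ to $[f,\fn_\la]$ in $\fb_\la$, and put $S_\la=f+V$. Since $\ad f$ is injective on $\fn$, the action map
\begin{equation}\label{prod}
N_\la\times S_\la\longrightarrow f+\fb_\la
\end{equation}
is an isomorphism. The space $S_\la$ has $k_\la(d,n)$ coordinates of bidegree $(d,n)$, and the restriction map $A_\la\to\CC[S_\la]$ is bigraded. Summing \eqref{k} over $d$ gives
\begin{equation}\label{count}
\sum_dk_\la(d,n)=r-\#\{\al\in R\mid\al(\la)=n\}.
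\end{equation}

\begin{defn}
A regular dominant $\la$ is \emph{short} if no regular element of $\widetilde W\la$ has smaller norm.
\end{defn}

\begin{prop}\label{p:finite}
If $\la$ is short, then $\chi:S_\la\to L^{++}\fc$ is finite. More precisely, for large $n_0$ it is the product of a finite map $\AA^{rn_0-|R_\la^+|}\to\AA^{rn_0}$ and the identity map of $\Spec\CC[a_{i,n}\mid n>n_0]$.
\end{prop}
\begin{proof}
Suppose $n>\al(\la)$ for all $\al$. Then the weight $n$ part of $V$ is a complement to $[f,\fn]t^n$ in $\fb t^n$. By \eqref{Kos}, the $a_{i,n}$ form a basis of the coordinates of weight $n$, up to polynomials in coordinates of smaller weight. With \eqref{count} this gives the product decomposition. As the map is graded, it remains to show that its fiber over $0$ is the point $f$.

Let $X$ be the set of points $g\bP_\la$ in the closure of $G(\cO_F)\bP_\la/\bP_\la$ such that $\Ad(g^{-1})f\in\fp_\la^+$. It is a projective variety. It is stable under the torus $2\rho(\mathbb G_m)$, because $f$ is an eigenvector. Since $\rho$ is regular, a fixed point has the form $w\bP_\la$ with $w$ in the affine Weyl group. Put $\mu=w\la$. The condition $f\in\fp_\mu^+$ says that $\mu$ is regular and dominant.

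Let $E$ be the irreducible representation of highest weight $\omega$. Filter $E(F)$ as we filtered $\fg(F)$. The inclusion $g^{-1}E(\cO_F)\subset E_{\la,-\omega(\la)}$ holds on $G(\cO_F)\bP_\la$, hence on its closure. For $g=w$ it says that $\omega(\mu)\le\omega(\la)$. So $\la-\mu$ is a nonnegative combination of simple coroots, and $|\mu|<|\la|$ unless $\mu=\la$. As $\la$ is short, $\mu=\la$.

Thus $X$ has a single fixed point. A projective variety of positive dimension with a linearized $\mathbb G_m$-action has at least two, so $X$ is a point.

Now let $\ga\in S_\la$ satisfy $\chi(\ga)=0$. By \eqref{Kos}, $\ga=\Ad(u^{-1})f$ with $u\in N(\cO_F)$. Then $u\bP_\la\in X$, so $u\in N_\la$, and $\ga=f$ by \eqref{prod}.
\end{proof}

\begin{prop}\label{p:dense}
If $\la$ is short, then $\Ad(\bP_\la)S_\la$ is dense in $\fp_\la^+$. Hence the restriction map $A_\la\to\CC[S_\la]$ is injective.
\end{prop}
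\begin{proof}
By Proposition \ref{p:finite}, there is $\ga\in S_\la$ at which $d\chi$ is injective on $V$. It suffices to show that $[\fp_\la,\ga]+\fb_\la$ surjects onto $\fp_\la^+/t^n\fp_\la^+$ for all $n$.

The pairing $\operatorname{Res}(\xi,\eta)\,dt/t$ identifies the continuous dual of $\fp_\la^+$ with $\fg(F)/\fp_\la$. A functional that kills $\fb_\la$ is represented by some $\xi\in\fn(F)$. If it also kills $[\fp_\la,\ga]$, then $[\xi,\ga]\in\fp_\la^+\cap\fb(F)=\fb_\la$.

By \eqref{prod} we have $\fb_\la=V\oplus[\fn_\la,\ga]$. Since $d\chi$ kills $[\xi,\ga]$ and $[\fn_\la,\ga]$, we get $[\xi,\ga]\in[\fn_\la,\ga]$. The map $\ad\ga$ is injective on $\fn(F)$ by \eqref{Kos}. So $\xi\in\fn_\la\subset\fp_\la$, and the functional is zero.
\end{proof}

\begin{cor}\label{c:bir}
If $\la$ is short and $\chi:S_\la\to L^{++}\fc$ is generically injective, then $A_\la=\CC[S_\la]$.
\end{cor}
\begin{proof}
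The extension $A_\la\subset\CC[S_\la]$ is finite and birational, and $A_\la$ is normal.
\end{proof}

\begin{lemma}\label{l:principal}
Let $m\ge1$. Then $\la=\rho/m$ is the only short element of $\widetilde W\la$, and $A_\la=\CC[S_\la]=\CC[a_{i,n}\mid n\ge d_i/m]$.
\end{lemma}
\begin{proof}
Every regular dominant element of $\frac1m\La$ is the sum of $\rho/m$ and a dominant element. This gives the first claim. The integer $n$ satisfies $n>j/m$ if and only if $n\ge(j+1)/m$. So we may take $V=\fg^e(F)\cap\fb_\la$. Then \eqref{Kos} identifies $S_\la$ with the stated coordinate subspace of $L^{++}\fc$, and Corollary \ref{c:bir} applies.
\end{proof}

\section{Reduction to vertices}\label{s:red}

Let $x$, $\fz$ and $M$ be as in \S\ref{ss:deg}.

\begin{lemma}\label{l:wall}
If $x'\in x+(\fz\cap\fa)$ and $R_{x'}=R_x$, then $A_x\cong A_{x'}$ as bigraded algebras over $\CC[L^{++}\fc]$.
\end{lemma}
\begin{proof}
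We first recall a standard fact. Let $H$ be reductive, and let $Q_\pm$ be parabolic subgroups with a common Levi subgroup $H_0$. Then
\begin{equation}\label{flop}
\CC[T^*(H/Q_+)]\cong\CC[T^*(H/Q_-)]
\end{equation}
as graded $H$-algebras over $\CC[\fh]$.

Indeed, let $\fz_0$ be the center of $\Lie H_0$, and put $Y_\pm=H\times^{Q_\pm}(\fz_0+\fu_\pm)$, where $\fu_\pm$ are the nilradicals. These are smooth and projective over $\fz_0\times\fh$. Over a dense open subset of $\fz_0$, both coincide with $\fz_0\times H/H_0$. So $\CC[Y_+]=\CC[Y_-]$, as both are the integral closure of $\CC[\fz_0\times\fh]$ in the same field. By Grauert--Riemenschneider vanishing, $H^{>0}(T^*(H/Q_\pm),\cO)=0$. Hence the fiber of $\CC[Y_\pm]$ at $0\in\fz_0$ is $\CC[T^*(H/Q_\pm)]$, which proves \eqref{flop}.

The points $x$ and $x'$ lie in open chambers of the hyperplane arrangement cut out on $x+(\fz\cap\fa)$ by the affine roots. We may assume that these chambers are adjacent. Let $y$ be a generic point of their common wall. Then $\bP_x$ and $\bP_{x'}$ are the preimages in $\bP_y$ of parabolic subgroups $Q_\pm\subset G_y$ with the same Levi subgroup $G_x$. We have
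\[
\bP_y\times^{\bP_x}\fp_x^+=\fp_y\times_{\fg_y}T^*(G_y/Q_+).
\]
Therefore
\[
A_x=\big(\CC[\fp_y]\otimes_{\CC[\fg_y]}\CC[T^*(G_y/Q_+)]\big)^{\bP_y},
\]
and likewise for $x'$ and $Q_-$. Now apply \eqref{flop}. It preserves the polynomial degree and the $y$-degree, and on invariants the latter is the loop weight.
\end{proof}

Let $\fp_{M,x}^+=\fp_x^+\cap\fm(F)$ and $\bP_{M,x}=\bP_x\cap M(F)$, and let $A_x^M$ be the corresponding ring of invariants. Each $\zeta\in\fz$ is fixed by $G_x$, so $\bP_x$ acts on $\zeta+\fp_x^+$. Put $A_x(\zeta)=\CC[\zeta+\fp_x^+]^{\bP_x}$. It is graded by the $x$-degree.

\begin{lemma}\label{l:mass}
If the centralizer of $\zeta$ is $M$, then restriction gives $A_x(\zeta)\cong A_x^M$. For every $\zeta\in\fz$ and every $n$,
\[
\dim(A_x)_n\ \ge\ \dim A_x(\zeta)_n\ \ge\ \dim(A_x^M)_n .
\]
\end{lemma}
\begin{proof}
Let $\mathfrak q=\fp_x^+\cap\fm^\perp(F)$. If the centralizer of $\zeta$ is $M$, then the map
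\[
\mathfrak q\times(\zeta+\fp_{M,x}^+)\to\zeta+\fp_x^+,\qquad(\xi,\ga)\mapsto e^{\ad\xi}\ga,
\]
is graded and has invertible differential at $(0,\zeta)$. So it is an isomorphism. Since $G_x\subset\bP_{M,x}$, we also have $\bP_x=\exp(\mathfrak q)\,\bP_{M,x}$. Thus
\[
\zeta+\fp_x^+=\bP_x\times^{\bP_{M,x}}(\zeta+\fp_{M,x}^+).
\]
The first claim follows, as $\zeta$ is central in $\fm$.

The space $A_x(\zeta)_n$ is cut out in the finite-dimensional space $\CC[\fp_x^+]_n$ by linear equations that depend polynomially on $\zeta$. So its dimension is upper semicontinuous in $\zeta$. This dimension is also invariant under scaling $\zeta$. The inequalities follow.
\end{proof}

Call $x$ a \emph{vertex} if $R_x$ spans $\ft^*$. The following will be proved in \S\ref{s:vert}.

\begin{prop}\label{p:vertex}
Let $G$ be simple. If $\la$ is a short vertex, then $A_\la=\CC[S_\la]$.
\end{prop}

For a vertex in $\La$ this is Lemma \ref{l:principal} with $m=1$. No other vertex occurs below when $\bP_x$ comes from a parabolic subgroup of $G$.

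\subsection{Proof of Theorem \ref{th:main}(1), (2) and (4)}\label{ss:pf}
Put $y=\la_M+z$. Since $z$ is generic, $R_y=R_x$ and $y$ is regular.

We claim that the dominant conjugate $\la$ of $y$ is short. A regular element of $y+\La$ has the form $\mu+z$, where $\mu\in\la_M+\La$ is not killed by any root in $R_x$. Its projection $\mu_M$ lies in $x_M+\La_M$ and is regular for $M$. So $|\mu|\ge|\mu_M|\ge|\la_M|$. If $|\mu|=|\la_M|$, then $\mu$ is orthogonal to $\fz$, and $|\mu+z|=|y|$. Otherwise $|\mu|\ge|\la_M|+\epsilon$, with $\epsilon>0$ independent of $\mu$, and then $|\mu+z|>|y|$ for small $z$. This proves the claim.

By Proposition \ref{p:dense}, $A_\la$ embeds in $\CC[S_\la]$. By \eqref{count}, the latter has
\begin{equation}\label{gen}
r-\#\{\al\in R_x\mid\al(\la_M)=n\}
\end{equation}
generators of weight $n$.

The point $\la_M$ is a vertex for each simple factor of $M$, and it is $W_M$-conjugate to a short one. The ring $A_y^M$ is the tensor product of $\CC[t\fz\tl t]$ and the rings attached to these factors. By Proposition \ref{p:vertex} and \eqref{count}, it is a polynomial ring, and its number of generators of weight $n$ is again \eqref{gen}. Lemma \ref{l:mass} now gives
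\begin{equation}\label{squeeze}
\dim\CC[S_\la]_n\ \ge\ \dim(A_\la)_n=\dim(A_y)_n\ \ge\ \dim(A_y^M)_n=\dim\CC[S_\la]_n .
\end{equation}
Hence $A_\la=\CC[S_\la]$.

Some translate of $x$ by $\La$ lies in $y+\fz$. So $A_x\cong A_y\cong A_\la$ by Lemma \ref{l:wall}. This proves (1) and (4), and (2) follows from Proposition \ref{p:finite}. \qed

\section{Proofs for vertices}\label{s:vert}

In this section $G$ is simple and adjoint, and $\la$ is a short vertex. Let $m$ be its order modulo $\La$, and put $s=1/m$. Then $\fp_\la^+=\fg_{\la,s}$. Setting $t=1$ identifies the part of $\la$-degree $j/m$ with a piece $\fg_j$ of a $\ZZ/m$-grading of $\fg$. The subalgebra $\fg_0$ is semisimple, with root system $R_\la$. We use the basic theory of such gradings \cite{Vi}.

\subsection{The building}\label{ss:build}
Let $\cB\supset\fa$ be the Bruhat--Tits building of $G$ over $F$. Write $d(y,y')$ for the vector distance, a dominant element of $\fa$.

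Let $\ga\in\fg_{y,s}$ be regular semisimple, with $y$ a rational point of $\cB$. Let $H$ be the reductive $F$-subgroup that contains the centralizer of $\ga$ and whose roots are those with $\operatorname{val}\al(\ga)>s$. Then
\begin{equation}\label{desc}
y\in\cB(H).
\end{equation}
Indeed, let $\sigma$ be the semisimple part of the leading term of $\ga$ at $y$. The leading term acts invertibly on the image of $\ad\sigma$. So successive approximation conjugates $\ga$ under $\bP_y^+$ into the twisted loop algebra of the centralizer of $\sigma$. This algebra is then a conjugate of $\Lie H$ under $\bP_y^+$.

\begin{lemma}\label{l:Kpt}
Let $\ga\in f+\fg^e(F)$, $p\ge0$ and $y\in\cB$, and suppose $\ga\in\fg_{y,p}$. Then $\ga\in\fg_{p\rho,p}$, and
\[
d(p'\rho,y)=(p-p')\rho+d(p\rho,y)\qquad\text{for }0\le p'\le p .
\]
\end{lemma}
\begin{proof}
Write $y=u\mu$ with $u\in N(F)$ and $\mu\in\fa$. Then $\Ad(u^{-1})\ga$ lies in $(f+\fb(F))\cap\fg_{\mu,p}$. The component $f$ shows that $\mu-p\rho$ is dominant. Hence the component of height $j\ge0$ has valuation at least $p(j+1)$.

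Since \eqref{Kos} is graded, the same bound holds for $\ga$, and the coordinates of $u$ of height $j$ have valuation at least $pj$. So $\ga\in\fg_{p\rho,p}$, and $u$ fixes $p'\rho$. Therefore $d(p'\rho,y)=\mu-p'\rho$.
\end{proof}

\begin{lemma}\label{l:crit}
We have $A_\la=\CC[S_\la]$ in each of the following cases.
\begin{enumerate}
\item[(a)] The centralizer of a general element of $\fp_\la^+$ is an anisotropic torus whose building is the point $\la$.
\item[(b)] A general element of $\fg_1$ is semisimple, and its centralizer $\fh$ in $\fg$ satisfies $\fh_0=[\fh,\fh]$.
\end{enumerate}
\end{lemma}
\begin{proof}
We verify the hypothesis of Corollary \ref{c:bir}. Let $a$ be a general point of $\chi(S_\la)$, and let $\ga\in f+\fg^e(\cO_F)$ be its Kostant representative. A point of $S_\la$ over $a$ equals $\Ad(u^{-1})\ga$ for a unique $u\in N(\cO_F)$. By \eqref{prod} it is determined by $y=u\la\in\cB$. We have
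\[
\ga\in\fg_{y,s},\qquad d(0,y)=\la .
\]
By Propositions \ref{p:finite} and \ref{p:dense}, every point of the fiber is a general element of $\fp_\la^+$. We must show that $y$ is determined by $\ga$. In case (a), it is the only point in the building of the centralizer of $\ga$.

Consider case (b), and let $H$ be as in \S\ref{ss:build}. Write $\ga=\ga_0+\ga'$, with $\ga_0$ in the center of $\Lie H$ and $\ga'$ in the derived algebra $\fh'$. Hypothesis (b) has three consequences:
\begin{itemize}
\item the center of $H$ is anisotropic, so $\cB(H)=\cB(H_{\ad})$;
\item $H_{\ad}$ is split, and $y$ is a hyperspecial vertex for it;
\item $\ga'\in\fh'_{y,1}$, because all $y$-degrees in $\fh'$ are integers.
\end{itemize}

By Lemma \ref{l:Kpt} and \eqref{desc}, the point $y_s=s\rho$ also lies in $\cB(H)$. The leading term of $\ga$ at $y_s$ lies in a Kostant slice, so it is regular. Hence the leading term of $\ga'$ in degree $s$ is a regular nilpotent element of $\fh'$. By the graded Jacobson--Morozov theorem, there is a pinning of $H_{\ad}$ over $F$ for which this term is $f_H$ and $y_s=s\rho_H$. Conjugating the pinning by the pro-unipotent radical of the stabilizer of $y_s$, we may also assume that $\ga'$ lies in the Kostant slice of $\fh'$.

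Put $y^*=\rho_H\in\cB(H)$. Lemma \ref{l:Kpt}, applied to $H_{\ad}$ with $p=1$, gives $\ga'\in\fh'_{y^*,1}$ and
\[
d_H(y_s,y^*)=\xi^*:=(1-s)\rho_H,\qquad d_H(y_s,y)=\xi:=\xi^*+d_H(y^*,y).
\]
In particular $\ga\in\fg_{y^*,s}$.

The center of $H$ is a torus, since $G$ is adjoint. As tori over $F$ have trivial $H^1$, the map $H(F)\to H_{\ad}(F)$ is onto. So the hyperspecial vertices $y$ and $y^*$ are conjugate under $H(F)$. It follows that $d(0,y^*)\in\widetilde W\la$, and this vector is regular by Lemma \ref{l:Kpt}. Since $\la$ is short,
\begin{equation}\label{far}
|d(0,y^*)|\ge|d(0,y)| .
\end{equation}

On the other hand, Lemma \ref{l:Kpt} gives $|d(0,y)|^2=\phi(\xi)$ and $|d(0,y^*)|^2=\phi(\xi^*)$, where
\[
\phi(\eta)=s^2|\rho|^2+2s\max_{w\in W}(\rho,w\eta)+|\eta|^2 .
\]
This function is $W$-invariant and strictly convex. The vectors $\xi^*$ and $\xi-\xi^*$ are dominant for $H$ and lie in the span of its coroots. So $\xi^*$ is in the convex hull of $W_H\xi$. Hence $\phi(\xi^*)<\phi(\xi)$ unless $\xi=\xi^*$. By \eqref{far}, $y=y^*$. As $y^*$ was constructed from $\ga$ alone, the lemma follows.
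\end{proof}

We now prove Proposition \ref{p:vertex} by going through the vertices with $m\ge2$.

\subsection{Involutions}
Let $m=2$. This covers all classical types. A general element of $\fg_1$ is semisimple, and $\fh_1$ is central in its centralizer $\fh$. So (b) holds exactly when $\fh_0$ is semisimple, that is, when the Satake diagram has no arrows.

The diagrams with arrows are those of $\mathfrak{su}(p,q)$, $\mathfrak{so}^*(4k+2)$, $\mathfrak{so}(p,p+2)$, $E_{6(2)}$ and $E_{6(-14)}$. Since $\fg_0$ is semisimple, only $\mathfrak{so}(p,p+2)$ and $E_{6(2)}$ can occur. These forms are quasi-split. So $\la\in\widetilde W\cdot\rho/2$, and Lemma \ref{l:principal} applies.

\subsection{Principal vertices}
There are twelve types of vertices with $m\ge3$. Six of them lie in $\widetilde W\cdot\rho/m$ (see the Kac coordinates in \cite{RLYG}), and are covered by Lemma \ref{l:principal}:
\[
2A_2\subset F_4,\quad 3A_2\subset E_6,\quad A_5A_2\subset E_7,\quad A_8,\ D_5A_3,\ 2A_4\subset E_8 .
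\]

\subsection{Four vertices in $E_7$ and $E_8$}
The table gives the generic stabilizer $\fh_0$ of $\fg_0$ on $\fg_1$. The first entry is taken from \cite{El}. The others follow from the normal forms of a pencil of $4\times4$ matrices, a pencil of skew forms, and an invertible $6\times6$ matrix.
\begin{center}\small
\begin{tabular}{l|l|l|l|l}
$R_\la\subset R$&$\fg_1$&$\fh_0$&$\dim\fg_j$&$\dim\fh_j$\\\hline
$E_6A_2\subset E_8$&$27\otimes3$&$\fsl_3$&$86,81,81$&$8,3,3$\\
$2A_3A_1\subset E_7$&$4\otimes4\otimes2$&$\CC^3$&$33,32,36,32$&$3,2,6,2$\\
$A_7A_1\subset E_8$&$\wedge^28\otimes2$&$\fsl_2^4$&$66,56,70,56$&$12,2,16,2$\\
$A_5A_2A_1\subset E_8$&$6\otimes3\otimes2$&$\fsl_3\times\fsl_2$&$46,36,45,40,45,36$&$11,1,10,5,10,1$
\end{tabular}
\end{center}
In each row $\fg_0$ is semisimple and the generic stabilizer is reductive. So general orbits are closed, by Popov's criterion \cite{PV}, and a general $\sigma\in\fg_1$ is semisimple. Let $\fh$ be its centralizer. The map $\ad\sigma$ identifies $\fg_j/\fh_j$ with $\fg_{j+1}/\fh_{j+1}$, which gives the last column. The spaces $\fh_{\pm1}$ are central in $\fh$. Thus (b) holds in the first row.

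In the other rows, $\fk=\bigoplus_{j\ne\pm1}\fh_j$ is a reductive ideal of $\fh$, of rank $3$, $4$ and $6$ respectively. We use the following remark. If a reductive algebra $\mathfrak l$ is graded by $\ZZ/p$ with $p=2$ or $3$, then
\begin{equation}\label{rank}
\rk\mathfrak l\ge(p-1)(\dim\mathfrak l_1-\dim\mathfrak l_0).
\end{equation}
In case of equality, a general element of $\mathfrak l_1$ is regular semisimple, and its centralizer meets $\mathfrak l_0$ trivially. Indeed, a Cartan subspace of $\mathfrak l_1$ has dimension at least $\dim\mathfrak l_1-\dim\mathfrak l_0$. The center of its centralizer contains it, and for $p=3$ also contains a dual subspace of $\mathfrak l_{-1}$.

In the second and third rows, equality holds in \eqref{rank} for $\fk=\fh_0\oplus\fh_2$.

In the last row, $[\fh_{\pm2},\fh_3]\subset\fh_{\pm1}\cap[\fh,\fh]=0$. So $\fk=\fk'\times\fk''$, where $\fk'$ lives in degrees $0,2,4$ and $\fk''$ in degrees $0,3$. By \eqref{rank},
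\[
\rk\fk'\ge2(10-\dim\fk'_0),\qquad\rk\fk''\ge5-\dim\fk''_0 .
\]
Also $\rk\fk'\ge\rk\fk'_0$, and the two ranks add up to $6$. As $\fk'_0\times\fk''_0=\fsl_3\times\fsl_2$, this forces $\fk'_0=\fsl_3$, and equality holds in both inequalities.

Now conjugate a general element of $\fp_\la^+$ into the twisted loop algebra of $\fh$, as in \S\ref{ss:build}. Its components in $\fk$, or in $\fk'$ and $\fk''$, have regular semisimple leading terms. A second such conjugation moves it into the twisted loop algebra of a graded Cartan subalgebra with no part of degree $0$. So (a) holds in the last three rows.

\subsection{Two vertices in $G_2$ and $F_4$}
For $A_2\subset G_2$, the long roots take integer values at $\la$. The values $1,1,2$ occur only on $\La$, so the values are $1,2,3$. Thus $\la$ is $\frac13$ on the short simple root and $1$ on the long one. By \eqref{k}, $S_\la$ has one coordinate in each of the bidegrees
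\[
(2,n\ge1),\qquad(6,n\ge4).
\]

For $A_3A_1\subset F_4$, use the standard coordinates, in which the vertex is $(0,\frac12,\frac12,\frac12)$. A regular translate has nonzero first coordinate, and its other coordinates have distinct absolute values. So $\la$ is conjugate to $(1,\frac52,\frac32,\frac12)$. It takes the values $\frac12,\frac12,\frac14,\frac14$ on $\al_1,\dots,\al_4$, where $\al_1,\al_2$ are long. The numbers $4\al(\la)$, listed by height, are
\[
2,2,1,1\mid4,3,2\mid5,4,4\mid6,6,5\mid8,7,6\mid9,8\mid10,10\mid11\mid12\mid14\mid16 .
\]
So $S_\la$ has one coordinate in each of the bidegrees
\[
(2,n\ge1),\qquad(6,n\ge2),\qquad(8,n\ge3),\qquad(12,n\ge5).
\]

In both cases we claim that the $a_{i,n}$ of these bidegrees have nonzero linear part on $S_\la$. The differential of $a_i$ at $f$ is the pairing with a nonzero element of $\fg^f$ of height $1-d_i$. We need this element to involve a root $-\al$ with $\al(\la)<n$.

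For $d_i=2$ the element is a multiple of $f$, and the claim is clear. For the bidegree $(6,2)$ in $F_4$, the only root of height $5$ with $\al(\la)\ge2$ is $\al=\al_1+2\al_2+2\al_3$. The space $\fg_{-\al}$ does not commute with $f$, since $\al+\al_4$ is a root. In the remaining bidegrees, all roots of height $d_i-1$ satisfy $\al(\la)<n$.

So $\chi$ is a closed embedding on $S_\la$, and Corollary \ref{c:bir} applies. This completes the proof of Proposition \ref{p:vertex}. \qed

\section{Freeness and Langlands duality}

\subsection{Proof of Theorem \ref{th:main}(3)}
Let $\bI\subset\bP_x$ be an Iwahori subgroup, with pro-unipotent radical $\bI^+$. By Bouthier, Kazhdan and Varshavsky \cite[Corollary 7.4.4]{BKV}, the map from $\Lie\bI$ to the arc space of $\fc$ is flat. So the $a_{i,n}$ with $1\le n\le n_0$ cut out a subscheme of codimension $rn_0$ in $\Lie\bI^+$. The subspace $\fp_x^+\subset\Lie\bI^+$ has codimension $|R_x^+|$. Hence the same functions cut out a subscheme of codimension at least $rn_0-|R_x^+|$ in $\fp_x^+$.

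For large $n_0$, the ring $A_x$ has exactly $rn_0-|R_x^+|$ generators of weight at most $n_0$. The ideal they generate contains these $a_{i,n}$. So they form a regular sequence in $\CC[\fp_x^+]$. As this holds for all large $n_0$, the graded module $\CC[\fp_x^+]$ is free over $A_x$. \qed

\subsection{Proof of Corollary \ref{c:strata}}
By freeness, each fiber of $\fp_x^+\to\fc_Q$ over a $\CC$-point is the spectrum of a nonzero countably generated $\CC$-algebra. So it has a $\CC$-point. Thus $\fc_Q$ and $\fu+t\fg\tl t$ have the same image in $L^{++}\fc$. Finally, $\Ad(G)\fu=\overline\cO$. \qed

\subsection{Proof of Theorem \ref{th:dual}}
Put $\widetilde A=\CC[\fz+\fp_x^+]^{\bP_x}$. By \eqref{squeeze} and Lemma \ref{l:wall}, both inequalities in Lemma \ref{l:mass} are equalities. So each $\widetilde A_n$ is the kernel of a matrix of constant rank over $\CC[\fz]$. Hence $\widetilde A$ has fiber $A_Q$ at $0\in\fz$. Over the set of $\zeta$ with centralizer $M$, it is identified with $\CC[\fz]\otimes A_x^M$.

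Let $L^+\fc$ be the arc space of $\fc$. By Theorem \ref{th:main}(2) and the graded Nakayama lemma, $\widetilde A$ is finite over $\CC[\fz\times L^+\fc]$. It is also normal. So it is the integral closure of $\CC[\fz\times L^+\fc]$ in the fraction field of $\CC[\fz]\otimes A_x^M$.

Put $\fc_M=\ft/W_M$. Lemma \ref{l:principal} with $m=1$ identifies $\Spec A_x^M$ with $t\cdot L^+\fc_M$, where $t$ acts through the scaling action on $\fc_M$. The map $\fz\times\Spec A_x^M\to L^+\fc$ sends $(\zeta,b)$ to the image of $\zeta+b$ under $\fc_M\to\fc$. All of these data depend only on $(\ft,W,W_M)$. So the same is true of $\widetilde A$ and of its fiber $A_Q$. \qed

\section{Proofs for the Hitchin base}

We use two results of \cite{BKVa}. The global nilpotent cone in $\cM$ is isotropic, so its dimension is at most $\dim\Bun$. The components of a general fiber of the Hitchin map are abelian varieties, up to the center of $G$.

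\subsection{Proof of Theorem \ref{th:global}(1)}
Finiteness follows from Theorem \ref{th:main}(2). By Proposition \ref{p:finite}, for large $n_0$ the scheme $\cA$ is the zero fiber of a graded map
\begin{equation}\label{eqs}
\cA_0\times\prod_c\AA^{rn_0-|R_{x_c}^+|}\longrightarrow\prod_c\AA^{rn_0}.
\end{equation}
We show that its differential at the origin is onto.

After a translation by $\La$ we may assume that $0\le\al_i(x_c)<1$ for all $i$. Then $\fp_{x_c}^+$ contains $t(e+\fg^f(\cO_F))$, which $\chi$ maps isomorphically onto $\prod_it^{d_i}\cO_F$. So the differential of $\fc_{x_c}\to L^{++}\fc$ at the origin has image containing $\prod_it^{d_i}\cO_F$. Moreover $\cA_0$ surjects onto $\prod_c\prod_it\cO_F/t^{d_i}\cO_F$, because $H^1(C,K^{d_i})=0$. Hence the differential of \eqref{eqs} is onto.

So $\cA$ is a positively graded scheme that is smooth at the origin, and is therefore an affine space. Its dimension is
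\[
\dim\cA_0-\sum_c|R_{x_c}^+|=(g-1)\dim G+\sum_c\big(|R^+|-|R_{x_c}^+|\big)=\dim\Bun .\qed
\]

\subsection{Proof of Theorem \ref{th:global}(2)}\label{ss:flat}
The fiber $h^{-1}(0)$ lies in the nilpotent cone. Using the contracting action of $\mathbb G_m$, all fibers have dimension at most $\dim\Bun$. So $\dim\cM\le2\dim\Bun$. A cotangent stack of this dimension is a local complete intersection of pure dimension $2\dim\Bun$. Since $\cA$ is smooth, $h$ is flat. Its image is open, $\mathbb G_m$-stable and contains $0$, so $h$ is surjective. \qed

\subsection{Proof of Theorem \ref{th:global}(3)}
The stack of $G$-bundles is very good in the sense of \cite{BD}, and parabolic structures only shrink automorphism groups. So $\cM$ is integral, and $E=H^0(\cM,\cO_\cM)$ is a domain. It is algebraic over $\CC[\cA]$, because functions are locally constant on general fibers. Hence any $\CC[\cA]$-algebra map $E\to\CC[\cA]$ is injective, and so bijective. It suffices to construct one.

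First, $E$ is unchanged when one point $x_c$ crosses a wall as in Lemma \ref{l:wall}. Let $y$ be on the wall, and let $\Bun_y$ be the stack with parahoric structure $\bP_y$ at $c$. Let $\cM'$ be the stack of Higgs bundles on it whose Higgs field at $c$ lies in $\fp_y\,dt/t$. The residue map $\cM'\to[\fg_y/G_y]$ has zero fiber $T^*\Bun_y$, which has the expected dimension by \S\ref{ss:flat}. As in that paragraph, the residue map is therefore flat.

The stacks on the two sides of the wall are the base changes of $\cM'$ to $[T^*(G_y/Q_\pm)/G_y]$. By flat base change and \eqref{flop}, they have the same ring of functions. This identification is compatible with the maps to $\cA$.

Let $\la$ be as in \S\ref{ss:par}, for the parabolic subgroup at $c$. The point $\la-\rho$ is conjugate under the affine Weyl group to $\rho_M-\rho+z$, which lies in $\fz$. So after crossing walls we may assume that $x_c=\la-\rho$, for each $c$.

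Now $h$ has a section. Choose a square root of $K$. For a point of $\cA$, take the usual Hitchin section over $C\setminus D$, on the $G$-bundle $K^{\rho}$. Near $c$ its Higgs field is $\Ad(t^{-\rho})\ga\,dt/t$, with $\ga\in f+\fg^e(\cO_F)$. The given point of $\fc_{x_c}\cong S_\la$ equals $\Ad(u^{-1})\ga$ for a unique $u\in N(\cO_F)$, which depends algebraically on the point. The coset $t^{-\rho}ut^{\rho}\,\bP_{\la-\rho}$ is then a parahoric structure at $c$ compatible with the Higgs field. Restriction to this section is the required map $E\to\CC[\cA]$. \qed

\section{Proof for the critical level}

We prove Theorem \ref{th:crit}. Let $x$ correspond to $Q$. The algebra $E_\nu=\End_{\widehat\fg}(\VV_\nu)$ is the space of vectors in $\VV_\nu$ on which $\fp_x$ acts by $\nu$. Since $\gr\VV_\nu=\CC[\fp_x^+]$, we have $\gr E_\nu\subset A_Q$. It remains to bound $E_\nu$ from below.

Let $\VV_\nu^M$ be the $\widehat\fm$-module of critical level induced from the character $\nu$ of $\fm\tl t$. By the Feigin--Frenkel theorem \cite{Fr}, its endomorphism algebra $E^M$ is commutative, with associated graded algebra $A_x^M$.

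Let $\mathcal F$ be the Fock module of the $\beta\gamma$-system of $U$. The parabolic Wakimoto homomorphism \cite[Theorem 6.3.1]{Fr} makes $\mathcal F\otimes\VV_\nu^M$ a $\widehat\fg$-module of critical level, on which $E^M$ acts faithfully by endomorphisms. Its vacuum vector defines a map
\[
\psi_\nu:\VV_\nu\longrightarrow\mathcal F\otimes\VV_\nu^M .
\]

Regard $\nu$ as a variable. Give $\nu$, the currents and the $\beta$-fields filtration degree $1$, and give the $\gamma$-fields degree $0$. Then $\psi$ is filtered, and $\gr\psi$ is the pull-back along the moment map
\[
U(\cO_F)\times\big(\fz+t(\fm+\fu^-)\tl t\big)\longrightarrow\fz+\fp_x^+,\qquad(u,\xi)\mapsto\Ad(u)\xi .
\]
Over a point $\zeta\in\fz$ with centralizer $M$, this map is graded with invertible differential, so it is an isomorphism. Hence, in each $x$-degree, $\psi$ is an injective map between free $\CC[\fz^*]$-modules of the same finite rank. So $\psi_\nu$ is an isomorphism for $\nu$ outside a countable union of hypersurfaces.

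For such $\nu$ we have $E^M\subset E_\nu$. By \eqref{squeeze} and semicontinuity,
\[
\dim(E_\nu)_n\ge\dim(A_x^M)_n=\dim(A_Q)_n\qquad\text{for all }\nu .
\]
Thus $\gr E_\nu=A_Q$ for all $\nu$. The algebras $E_\nu$ form a flat family whose very general member is $E^M$. So they are all commutative. The last assertions follow from Theorem \ref{th:main}(1) and (3). \qed

\section{Comments}

\subsection{The codimension formula}
By \eqref{count}, the ring $A_Q$ has $|R_M^+|$ fewer generators than $\CC[L^{++}\fc]$ in weights up to any large bound. This number is the dimension of the Springer fiber of the Richardson orbit. So Corollary \ref{c:strata} gives a new proof, for these orbits, of the irreducibility and the codimension formula in \cite[Theorem 6.1]{Y}. The finite cover cannot be replaced by the image, since the image is singular for some parabolic subgroups in type $D$ \cite{BK}.

\subsection{What is not proved here}
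The prediction of \cite{CDT} concerns all special nilpotent orbits, together with certain covers. We have treated the covers given by the maps $T^*(G/Q)\to\fg$. For other special orbits one would need an analogue of Proposition \ref{p:vertex} for rigid orbits, which we do not have. Theorem \ref{th:global}(3) is proved only for parabolic structures. Finally, Theorem \ref{th:dual} identifies the bases of Langlands dual Hitchin systems, and we make no claim about their fibers.

\end{document}
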